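\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb,esint}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{proposition}[equation]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}

\newcommand{\bR}{\mathbb R}
\newcommand{\bM}{\mathbb M}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\eps}{\varepsilon}
\newcommand{\tp}{{}^t\!}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Div}{\operatorname{div}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\av}{\operatorname{av}}
\newcommand{\ip}[1]{\langle#1\rangle}
\newcommand{\norm}[1]{\lVert#1\rVert}

\begin{document}
\title[Green's matrices at most points and scales]
{Green's matrices of elliptic systems with measurable coefficients at most points and scales}
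\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The heat kernel and the Green's matrix of every strongly elliptic system with bounded measurable coefficients are close, at most points and scales, to those of a system with constant coefficients. We prove that the squared relative errors form a Carleson measure whose norm depends on the coefficients only through their ellipticity. No regularity, symmetry, periodicity or randomness is assumed. We also bound the number of wide spectral gaps in terms of the ellipticity alone.
\end{abstract}

\maketitle

\section{Introduction}
The subject of this article is the heat kernel $K(t,x,y)$ and the Green's matrix $G(x,y)$ of the strongly elliptic system
\[
(Lu)^i=\sum_{j=1}^N\sum_{\alpha,\beta=1}^n
D_\alpha\big(A^{\alpha\beta}_{ij}(x)D_\beta u^j\big),\qquad i=1,\dots,N,
\]
with the Dirichlet condition on an open set $\Omega\subset\bR^n$, $n\ge2$. The coefficients are only bounded and measurable. The basic question about these kernels is how far they resemble the kernels of systems with constant coefficients. For general coefficients, the known uniform answers are bounds on their size and oscillation. Asymptotic formulas with controlled errors have required continuity or some structure, such as periodicity.

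We show that no structure is needed. To each point $y$ and radius $r$ we attach a constant strongly elliptic tensor $\bar A(y,r)$, computed from the coefficients in a cube of radius $r$ about $y$. Let $\eps(y,r)$ be the relative $L^2$ error made in replacing $K(r^2,\cdot,y)$ by the heat kernel of $\bar A(y,r)$. Theorem~\ref{thmK} states that for every ball $B$ of radius $R$,
\[
\int_{B\cap\Omega}\int_0^{\min(R,\,\dist(y,\partial\Omega))}
\eps(y,r)^2\,\frac{dr}r\,dy\le C|B|,
\]
where $C$ depends only on $n$, $N$ and the ellipticity constants. Thus, on average over $y$, the error exceeds $\delta$ on at most $C\delta^{-2}$ of the infinitely many scales. Theorem~\ref{thmG} gives the same estimate for the Green's matrix and for a two-scale expansion of its gradient. In the plane these results imply pointwise ones. To our knowledge they are new even for a single symmetric equation. In that case they say that every uniformly elliptic diffusion obeys a local central limit theorem at most times, from most starting points.

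Lebesgue's differentiation theorem shows that a fixed operator looks constant near almost every point as $r\to0$. That fact has no uniformity in the coefficients, gives no summability, and says nothing about large scales. Indeed, at most of the scales which concern us the coefficients may be far from constant, and $\bar A(y,r)$ is not their average.

We now recall earlier work. For scalar equations, the size of the Green's function was determined by Littman, Stampacchia and Weinberger \cite{LSW} and by Gr\"uter and Widman \cite{GW}. The heat kernel was estimated by Nash \cite{Nash} and Aronson \cite{Aro}. For planar complex equations and systems, heat kernel bounds are due to Auscher, McIntosh and Tchamitchian \cite{AMcT} and Kim \cite{Kim}. Logarithmic bounds for planar Green's matrices were proved by Dolzmann and M\"uller \cite{DM} and, without boundary regularity, by Dong and Kim \cite{DK}. The latter paper is our starting point, and we follow it in passing from the heat kernel to the Green's matrix. For $n\ge3$, De Giorgi's example \cite{DG} excludes pointwise bounds in general. They hold when solutions satisfy H\"older estimates \cite{HK,CDK}. Conlon, Giunti and Otto \cite{CGO} constructed the Green's matrix for almost every pole without that assumption and bounded it in the mean.

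Asymptotic formulas belong to homogenization theory. See \cite{AL,KLS,Wang} for periodic coefficients and \cite{AKM,PWX} for random coefficients with quantitative mixing. Ergodicity alone gives convergence without a rate \cite{AK}. Bella, Giunti and Otto \cite{BGO} showed, for deterministic coefficients, that an expansion of the Green's matrix follows if the correctors are assumed to be small. Our Theorem~\ref{thmB} says that they are always small outside a Carleson family of cubes. It is an analogue for operators of Dorronsoro's theorem \cite{Dor} on affine approximation of functions. It also has a close relative in the solution of the Kato problem \cite{AHLMT,AHMT,AKMc}, where a Carleson estimate is proved for $r(1-r^2L)^{-1}\Div A$, which is a regularized corrector divided by $r$. We do not use those results. Our proof adapts the subadditive method of Dal Maso and Modica \cite{DMM}, Armstrong and Smart \cite{AS}, and Armstrong, Kuusi and Mourrat \cite{AKM}; see \cite{AADKM} for another deterministic use of it. A telescoping sum replaces the independence assumption. To reach the kernels we use the oscillating test functions of Murat and Tartar \cite{MT}, the weights of Davies \cite{Dav}, and a Hilbert--Schmidt argument in the spirit of \cite{CGO}. An algebraic step prevents any loss of exponent.

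Section~\ref{sec2} contains the notation and the statements. Theorems~\ref{thmB}, \ref{thmK} and \ref{thmG} are proved in Sections~\ref{sec3}, \ref{sec4} and \ref{sec5}. In Section~\ref{sec6} we bound the number of spectral gaps and show that the exponent $2$ in Theorem~\ref{thmK} is optimal.

\section{Preliminaries and main results}\label{sec2}

\subsection{Strongly elliptic systems}
Let $\bM$ be the Euclidean space of real $N\times n$ matrices. We regard $A(x)$ as a linear map of $\bM$, so that $Lu=\Div(ADu)$. We assume that $A$ is measurable on $\bR^n$ and that
\begin{equation}\label{ell}
A(x)p\cdot p\ge\lambda|p|^2,\qquad |A(x)p|\le\Lambda|p|\qquad\forall p\in\bM.
\end{equation}
Coefficients given only on $\Omega$ may be extended by $\lambda I$. Complex systems are included by doubling $N$. The transposed operator is $\tp Lu=\Div(\tp ADu)$. The letters $C$ and $c$ denote positive constants depending only on $n,N,\lambda,\Lambda$.

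We write $B_r=B_r(0)$, $Q_r(y)=y+(-r,r)^n$ and $d_y=\dist(y,\partial\Omega)$, with $d_y=\infty$ if $\Omega=\bR^n$. Cubes have sides parallel to the axes. For a cube $Q$, its side length is $\ell(Q)$, the mean of $f$ is $(f)_Q$, and $\norm f_Q^2=\fint_Q|f|^2$. Functions on $\Omega$ are extended by zero, and $\ip{f,g}=\int_{\bR^n} f\cdot g$.

\subsection{Heat kernels and Green's matrices}
Let $S_tf=e^{tL}(f|_\Omega)$ be the Dirichlet semigroup. For $a\in\bR$, let $H_a$ be the space with norm $\norm f_{(a)}=\norm{e^{a|x|}f}_{L^2}$. We use the Gaffney--Davies estimate
\begin{equation}\label{davies}
\norm{S_tf}_{(a)}+\sqrt t\,\norm{DS_tf}_{(a)}\le Ce^{Ca^2t}\norm f_{(a)}.
\end{equation}
It holds because the form of $-L$, conjugated by $e^{a\min(|x|,j)}$ and shifted by $Ca^2$, is coercive and sectorial uniformly in $a$ and $j$; cf.\ \cite{Dav}.

Let $Y^{1,2}_0(\Omega)$ be the completion of $C_c^\infty(\Omega)$ in the norm $\norm{Dv}_{L^2}$. It embeds in $L^2_{loc}(\bR^n)$, and hence in $H_{-1}$, if $n\ge3$ or if $\Omega$ is a planar Green domain (see \cite{DK}). In these cases, for $f\in L^2(\Omega)^N$ with bounded support, $\cG f$ denotes the solution in $Y^{1,2}_0(\Omega)^N$ of $Lu=-f$.

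The heat kernel $K(t,x,y)$ and the Green's matrix $G(x,y)$ are the Schwartz kernels of $S_t$ and $\cG$. Our proofs show that $K(t,\cdot,\cdot)$ is locally square integrable, and that $G$ is so in $\{0<|x-y|<d_y\}$. We fix a jointly measurable version of $K$.

Let $\cA$ be the compact convex set of constant tensors satisfying \eqref{ell} with $\Lambda^2/\lambda$ in place of $\Lambda$. For $A_0\in\cA$, let $K_{A_0}(t,x)$ be the heat kernel on $\bR^n$. A shift of contour in its Fourier integral gives the classical bounds
\begin{equation}\label{gauss}
|D^jK_{A_0}(t,x)|+\frac{|D^j(K_{A_0}-K_{A_1})(t,x)|}{|A_0-A_1|}
\le C_j\,t^{-(n+j)/2}e^{-c|x|^2/t}
\end{equation}
for distinct $A_0,A_1\in\cA$. The fundamental matrix is $\Gamma_{A_0}(x)=\int_0^\infty K_{A_0}(t,x)\,dt$ if $n\ge3$. If $n=2$, we subtract $K_{A_0}(t,0)$ from the integrand for $t>1$.

\subsection{The effective coefficients of a cube}
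For a cube $Q$ and $p\in\bM$, let $\phi_Qp\in W^{1,2}_0(Q)^N$ solve $\Div A(p+D\phi_Qp)=0$. The corrector $\phi_Q$ is linear in $p$. Put
\[
g_Q=I+D\phi_Q,\qquad \bar A_Q=(Ag_Q)_Q,\qquad F_Q=Ag_Q-\bar A_Q.
\]
Each $F_Qp$ has mean zero and is divergence free in $Q$. A star marks the same objects for $\tp A$. The equations give
\[
\bar A_Qp\cdot p=\fint_QAg_Qp\cdot g_Qp,\qquad
\bar A_Qp\cdot q=\fint_QAg_Qp\cdot g_Q^*q.
\]
Since $(g_Qp)_Q=p$, it follows that
\begin{equation}\label{basic}
|p|\le\norm{g_Qp}_Q\le(\Lambda/\lambda)|p|,\qquad
\bar A_Q\in\cA,\qquad \bar A_Q^*=\tp\bar A_Q.
\end{equation}
We measure the corrector and its flux by
\[
\beta_A(Q)=\frac1{\ell(Q)}\Big(\norm{\phi_Q}_Q+
\sup\Big\{\Big|\fint_QF_Q\psi\Big|:\psi\in W_0^{1,2}(Q),\ \norm{D\psi}_Q\le1\Big\}\Big),
\]
and set $\beta=\beta_A+\beta_{\tp A}$. Note that $\beta\le C$.

For $Q=Q_r(y)$ we write $\bar A(y,r)$, $\beta(y,r)$ and $g_{y,r}$. The kernels of $\bar A(y,r)$ are denoted by $K_{y,r}$ and $\Gamma_{y,r}$.

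\subsection{Main results}
In the following statements $A$ is any field satisfying \eqref{ell}, and $B$ is any ball, of radius $R$.

\begin{theorem}\label{thmB}
We have
\[
\int_B\int_0^R\beta(y,r)^2\,\frac{dr}r\,dy\le C|B|.
\]
\end{theorem}

\begin{theorem}\label{thmK}
There is $\kappa=\kappa(n,N,\lambda,\Lambda)>0$ with the following property. Let $\Omega\subset\bR^n$ be any open set, and put
\[
\eps_K(y,r)^2=r^n\int_{\bR^n}e^{\kappa|x-y|^2/r^2}
\,|K(r^2,x,y)-K_{y,r}(r^2,x-y)|^2\,dx.
\]
Then
\begin{equation}\label{carlK}
\int_{B\cap\Omega}\int_0^{\min(R,d_y)}\eps_K(y,r)^2\,\frac{dr}r\,dy\le C|B|.
\end{equation}
\end{theorem}

For the Green's matrix in the plane, we need a constant $C_P$ such that
\begin{equation}\label{poinc}
\norm v_{L^2(B_{d_z}(z))}\le C_P\,d_z\norm{Dv}_{L^2}
\qquad\forall v\in C_c^\infty(\Omega),\quad\forall z\in 2B\cap\Omega.
\end{equation}
If $\Omega\ne\bR^2$ is simply connected, Ancona's Hardy inequality $\int|v|^2d_x^{-2}\le16\int|Dv|^2$ \cite{Anc} gives $C_P=8$ for all $B$. This covers domains above Lipschitz graphs. In any Green domain, for example one of finite area or width, some $C_P$ exists when $\overline{2B}\subset\Omega$.

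\begin{theorem}\label{thmG}
Let $\Omega$ be any open set if $n\ge3$, and a Green domain satisfying \eqref{poinc} if $n=2$. For $r<d_y$ put
\begin{align*}
\eps_G(y,r)^2={}&r^{n-4}\min_H\int_{r/4<|x-y|<r}|G(x,y)-\Gamma_{y,r}(x-y)-H|^2\,dx\\
&+r^{n-2}\int_{r/2<|x-y|<3r/4}|D_xG(x,y)-g_{y,r}(x)D\Gamma_{y,r}(x-y)|^2\,dx,
\end{align*}
where $H=0$ if $n\ge3$, and $H$ ranges over constant matrices if $n=2$. Then
\begin{equation}\label{carlG}
\int_{B\cap\Omega}\int_0^{\min(R,d_y)}\eps_G(y,r)^2\,\frac{dr}r\,dy\le C|B|.
\end{equation}
If $n=2$, the constant depends also on $C_P$.
\end{theorem}

\begin{corollary}\label{cor}
Let $n=2$ or $N=1$. There is $\vartheta=\vartheta(n,N,\lambda,\Lambda)>0$ such that, whenever $\eps_G(y,r)\le1$, the minimizing $H$ satisfies
\[
|G(x,y)-\Gamma_{y,r}(x-y)-H|\le C\eps_G(y,r)^\vartheta\,r^{2-n}
\quad\text{for } r/2<|x-y|<3r/4.
\]
If $\Omega=\bR^n$, then for all $x$,
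\[
|K(r^2,x,y)-K_{y,r}(r^2,x-y)|\le C\eps_K(y,r)^\vartheta\,r^{-n}e^{-c|x-y|^2/r^2}.
\]
\end{corollary}

\begin{remark}
Let $\Omega=\bR^n$, and let $A$ be random with a law invariant under $\mathbb Z^n$. Taking expectations in \eqref{carlK} and letting $R\to\infty$, we get
\[
\int_0^\infty\mathbb E\int_{(0,1)^n}\eps_K(y,r)^2\,dy\,\frac{dr}r\le C.
\]
Neither mixing nor ergodicity is required.
\end{remark}

\section{Proof of Theorem~\ref{thmB}}\label{sec3}
We may assume that $B=B_R$. The estimate involves only the coefficients in $Q_{2R}(0)$, so we replace $A$ by its periodic extension from that cube.

Let $\cD_i(Q)$ be the partition of $Q$ into $3^{in}$ equal cubes, and let $\av_i$ denote the average over $Q'\in\cD_i(Q)$. For a function $X$ of cubes, let $[X]_\ell$ be its mean over the cubes of side $\ell$, as the center ranges over a period. All the functions used below are periodic. They are also continuous, because after rescaling to a fixed cube the coefficients vary continuously in measure. Periodicity gives
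\begin{equation}\label{stat}
[\av_iX]_\ell=[X]_{3^{-i}\ell}.
\end{equation}
We call $X\ge0$ \emph{summable} if $\sum_{k\in\mathbb Z}[X]_{3^k\ell}\le C$ for every $\ell>0$. It suffices to show that $\beta_A^2$ is summable. The theorem then follows by integrating over $1<\ell<3$ and repeating the argument for $\tp A$.

\subsection{A monotone quantity}
Let $V(Q)$ be the closed subspace of $L^2(Q;\bM)$ formed by the gradients of solutions of $Lu=0$ in $W^{1,2}(Q)^N$. For $P=(p,q)\in\bM^2$, let $v_QP$ be the orthogonal projection of $\tp Ap+q$ onto $V(Q)$. Thus
\begin{equation}\label{riesz}
\fint_Qv_QP\cdot v=p\cdot(Av)_Q+q\cdot(v)_Q\qquad\forall v\in V(Q).
\end{equation}
Define a linear map of $\bM^2$ by
\[
M_QP=\big((Av_QP)_Q,\ (v_QP)_Q\big).
\]
By \eqref{riesz}, $P'\cdot M_QP=\fint_Qv_QP'\cdot v_QP$. Hence $M_Q$ is symmetric and $0\le M_Q\le C$. Taking $P=(0,q)$ and $v=g_Qq$ in \eqref{riesz}, we also find from \eqref{basic} that
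\begin{equation}\label{lower}
(0,q)\cdot M_Q(0,q)\ge(\lambda/\Lambda)^2|q|^2.
\end{equation}
Put
\[
\Phi(Q)=\tr M_Q+\tr M_Q^2,\qquad \Delta_i(Q)=\av_i\Phi(Q')-\Phi(Q).
\]

\begin{lemma}\label{lemM}
For $|P|\le1$ and $i\ge1$,
\begin{equation}\label{defect}
\av_i\big(\norm{v_{Q'}P-v_QP}_{Q'}^2+|M_{Q'}-M_Q|^2\big)\le\Delta_i(Q).
\end{equation}
Moreover, $\theta^2:=\sum_{i\ge1}3^{-i}\Delta_i$ is summable.
\end{lemma}

\begin{proof}
The restriction of $v_QP$ to $Q'$ lies in $V(Q')$. Applying \eqref{riesz} on each $Q'$, we get $\av_i\fint_{Q'}v_{Q'}P\cdot v_QP=P\cdot M_QP$. Therefore
\[
\av_i\norm{v_{Q'}P-v_QP}_{Q'}^2=P\cdot WP,\qquad W:=\av_iM_{Q'}-M_Q.
\]
In particular $W\ge0$, and the left side is at most $\tr W$. Next,
\[
\av_i|M_{Q'}-M_Q|^2=\av_i\tr M_{Q'}^2-\tr M_Q^2-2\tr(M_QW),
\]
and $\tr(M_QW)\ge0$. This proves \eqref{defect}. By \eqref{stat}, the series $\sum_k[\Delta_i]_{3^k\ell}$ telescopes, and its sum is at most $i\sup\Phi\le Ci$. So $\theta^2$ is summable.
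\end{proof}

\subsection{The mean flux is determined by the mean gradient}
Define
\[
\alpha(Q)=\max_{|p|=1}\min_q\norm{v_Q(p,q)}_Q,\qquad
\omega(Q)^2=\av_1|\bar A_{Q'}-\bar A_Q|^2.
\]

\begin{lemma}\label{lemA}
The functions $\alpha^2$ and $\omega^2$ are summable, and
\begin{equation}\label{flux}
\big|\big((A-\bar A_Q)v\big)_Q\big|\le C\alpha(Q)\norm v_Q\qquad\forall v\in V(Q).
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{lower}, the minimum over $q$ is attained at the unique $q$ for which $(v_Q(p,q))_Q=0$. Write it as $q=-\tp\hat A_Qp$. In terms of the blocks of $M_Q$ we have $\tp\hat A_Q=M_{22}^{-1}M_{21}$, so $\hat A_Q$ is a bounded Lipschitz function of $M_Q$. By \eqref{riesz},
\[
|(Av)_Q-\hat A_Q(v)_Q|\le\alpha(Q)\norm v_Q\qquad\forall v\in V(Q).
\]
Taking $v=g_Qp$ gives $|\bar A_Q-\hat A_Q|\le C\alpha(Q)$. This proves \eqref{flux}. Together with \eqref{defect}, it also gives
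\[
\omega^2\le C(\Delta_1+\alpha^2+\av_1\alpha^2).
\]
By Lemma~\ref{lemM}, it remains only to prove that the central cube $Q^\circ\in\cD_1(Q)$ satisfies
\begin{equation}\label{central}
\alpha(Q^\circ)\le C\theta(Q).
\end{equation}

We may assume $\ell(Q)=1$. Let $|p|=1$ and $P=(p,-\tp\hat A_Qp)$. Write $v_QP=Du$ with $(u)_Q=0$. Since $(Du)_Q=0$,
\[
(Du)_{Q'}=(v_QP-v_{Q'}P)_{Q'}+\big((v_{Q'}P)_{Q'}-(v_QP)_Q\big).
\]
The last term is a component of $(M_{Q'}-M_Q)P$. Let $E_i$ be the operator of averaging over the cubes of $\cD_i(Q)$. Then \eqref{defect} gives $\norm{E_iDu}_Q^2\le C\Delta_i(Q)$.

We now use the multiscale Poincar\'e argument of \cite{AKM}. Let $\psi$ solve $-\Div D\psi=u$ in $Q$ with the Neumann condition. Cosine series show that $\norm{D^2\psi}_Q\le\norm u_Q$. Since $E_0Du=0$, Poincar\'e's inequality on the small cubes yields
\[
\norm u_Q^2=\fint_QDu\cdot D\psi
=\sum_{i\ge1}\fint_QE_iDu\cdot(E_i-E_{i-1})D\psi
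\le C\sum_{i\ge1}3^{-i}\Delta_i(Q)^{1/2}\norm u_Q.
\]
Thus $\norm u_Q\le C\theta(Q)$. As $u$ is a solution, Caccioppoli's inequality gives $\norm{v_QP}_{Q^\circ}\le C\theta(Q)$. By \eqref{defect} with $i=1$, we get $\norm{v_{Q^\circ}P}_{Q^\circ}\le C\theta(Q)$. This implies \eqref{central}.
\end{proof}

\subsection{Estimate of the correctors}
We first claim that
\begin{equation}\label{neum}
\Big|\fint_QF_Qp\cdot Dw\Big|\le C\alpha^*(Q)\,|p|\,\norm{Dw}_Q
\qquad\forall w\in W^{1,2}(Q)^N.
\end{equation}
Let $\tilde w$ solve $\tp L\tilde w=0$ with the boundary values of $w$, so that $\norm{D\tilde w}_Q\le C\norm{Dw}_Q$. Since $F_Qp$ is divergence free, we may replace $w$ by $\tilde w$ on the left. Since $\int_QAD\phi_Qp\cdot D\tilde w=0$, the mean then equals $p\cdot\big((\tp A-\tp\bar A_Q)D\tilde w\big)_Q$. So \eqref{neum} follows from \eqref{flux} for $\tp A$.

Put $\delta^2=\omega^2+\av_1(\alpha^*)^2$. This function is summable by Lemma~\ref{lemA}. With sums over $Q'\in\cD_1(Q)$, define
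\[
\chi_Q=\phi_Q-\sum\phi_{Q'},\qquad
Z_Q=F_Q-\sum1_{Q'}F_{Q'}=AD\chi_Q+\sum1_{Q'}(\bar A_{Q'}-\bar A_Q).
\]
The function $w=\chi_Qp$ lies in $W_0^{1,2}(Q)^N$. The equation for $\phi_Q$ and the identity $(Dw)_Q=0$ give
\[
\fint_QADw\cdot Dw=-\av_1\fint_{Q'}(F_{Q'}+\bar A_{Q'}-\bar A_Q)p\cdot Dw.
\]
By \eqref{neum} on each $Q'$, the right side is at most $C\delta(Q)|p|\norm{Dw}_Q$. Hence
\[
\norm{D\chi_Q}_Q+\norm{Z_Q}_Q\le C\delta(Q).
\]
Now $\chi_Q$ vanishes on $\partial Q$ and $Z_Q$ has mean zero. Poincar\'e's inequality therefore gives, for every $\psi\in W^{1,2}(Q)$,
\begin{equation}\label{incr}
\norm{\chi_Q}_Q\le C\ell(Q)\delta(Q),\qquad
\Big|\fint_QZ_Q\psi\Big|\le C\ell(Q)\delta(Q)\norm{D\psi}_Q.
\end{equation}
The same bounds hold for $\phi_Q$ and $F_Q$ with $1$ in place of $\delta(Q)$.

For every $j$ we have
\[
\phi_Q=\sum_{i<j}\ \sum_{Q'\in\cD_i(Q)}\chi_{Q'}+\sum_{Q'\in\cD_j(Q)}\phi_{Q'},
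\]
and likewise for $F_Q$. We apply \eqref{incr} to each term and let $j\to\infty$. The result is
\[
\beta_A(Q)\le C\sum_{i\ge0}3^{-i}(\av_i\delta^2)^{1/2},
\quad\text{so that}\quad
\beta_A^2\le C\sum_{i\ge0}3^{-i}\av_i\delta^2.
\]
By \eqref{stat}, $\beta_A^2$ is summable. This proves Theorem~\ref{thmB}.\qed

\section{Proof of Theorem~\ref{thmK}}\label{sec4}
From now on $A$ is again the original field.

\subsection{Oscillating test functions}

\begin{lemma}\label{lemT}
Let $u\in W^{1,2}(Q)^N$ with $Lu\in L^2(Q)^N$. For $\psi\in C_c^\infty(Q)$ and $b\in\bR^N$,
\[
\Big|\int\psi\,(A-\bar A_Q)Du\Big|\le C\beta(Q)\ell(Q)^{1+n/2}
\big\lVert\,|\psi||Lu|+|D\psi||Du|+|D^2\psi||u-b|\,\big\rVert_{L^2}.
\]
\end{lemma}

\begin{proof}
Let $|p|=1$, $\phi=\phi_Q^*p$ and $F=F_Q^*p$. By \eqref{basic},
\[
p\cdot(A-\bar A_Q)Du=F\cdot Du-D\phi\cdot ADu.
\]
We test $\Div F=0$ with $\psi(u-b)$, and the equation for $u$ with $\psi\phi$. This gives
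\[
\int\psi\,p\cdot(A-\bar A_Q)Du
=-\int F\cdot\big((u-b)\otimes D\psi\big)
+\int(\phi\otimes D\psi)\cdot ADu+\int\psi\,\phi\cdot Lu.
\]
The claim follows from the definition of $\beta_{\tp A}(Q)$.
\end{proof}

\begin{lemma}\label{lemC}
If $Q'\subset Q$ and $\ell(Q')\ge\ell(Q)/2$, then
$|\bar A_Q-\bar A_{Q'}|\le C(\beta(Q)+\beta(Q'))$.
\end{lemma}

\begin{proof}
Assume $\ell(Q)=1$. Take $\psi\in C_c^\infty(Q')$ with $\int\psi=1$ and $\norm\psi_{C^2}\le C$. For $|p|=1$, the solution $u=px+\phi_Qp$ satisfies
\[
\Big|\int\psi ADu-\bar A_Qp\Big|+\Big|\int\psi Du-p\Big|\le C\beta(Q).
\]
Lemma~\ref{lemT} on $Q'$ gives $|\int\psi(A-\bar A_{Q'})Du|\le C\beta(Q')$. Combine the two bounds.
\end{proof}

For $z\in\Omega$ put
\[
\gamma(z,r)=(r/d_z)^{1/2}+\sum_{k\ge0}2^{-k/2}\beta(z,2^kr).
\]
We shall estimate the kernels for $y\in B_{r/4}(z)$ when $d_z>3r/4$. By translation and scaling we may take
\begin{equation}\label{normal}
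z=0,\qquad r=1,\qquad d:=d_0>3/4,\qquad\gamma:=\gamma(0,1)\le C.
\end{equation}
Let $A_0=\bar A(0,1)$, and let $L_0$ and $S_t^0$ be its operator and semigroup on $\bR^n$. Applying Lemma~\ref{lemC} twice inside $Q_2(0)$, we obtain
\begin{equation}\label{center}
|\bar A(y,1)-A_0|\le C(\gamma+\beta(y,1))\qquad\forall y\in B_{1/4}.
\end{equation}

Set $\gamma_k=\sum_{j=0}^k\beta(0,2^j)$ if $Q_{2^k}(0)\subset\Omega$, and $\gamma_k=1$ otherwise. In the second case $2^k\ge d/\sqrt n$. Hence
\begin{equation}\label{gsum}
\sum_{k\ge0}2^{-k/2}\gamma_k\le C\gamma.
\end{equation}
Fix a smooth partition of unity $1=\sum_{k\ge0}\zeta_k$ with $\zeta_k\in C_c^\infty(B_{2^k})$ and $|D^j\zeta_k|\le C_j2^{-jk}$, such that $\zeta_k=0$ on $B_{2^{k-2}}$ for $k\ge1$.

Suppose that $u\in W^{1,2}_{loc}(\bR^n)^N$ and that $Lu$, computed in $\Omega$ and extended by zero, belongs to $L^2$. Define
\[
\cE(u,w)=\ip{Lu,w}-\ip{u,\tp L_0w}.
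\]

\begin{lemma}\label{lemE}
Let $\ell=2^k$, $w\in C_c^\infty(B_\ell)^N$ and $b\in\bR^N$. Then $|\cE(u,w)|$ is at most
\[
C\gamma_k\ell^{n/2}\big\lVert(|w|+\ell|Dw|)|Lu|+(|Dw|+\ell|D^2w|)|Du|
+\ell|D^3w||u-b|\,\big\rVert_{L^2}.
\]
\end{lemma}

\begin{proof}
We have $\cE(u,w)=\ip{Lu,w}+\ip{A_0Du,Dw}$. If $Q_\ell(0)\not\subset\Omega$, use the Cauchy--Schwarz inequality. Otherwise $\cE(u,w)=-\ip{(A-A_0)Du,Dw}$. By Lemma~\ref{lemC}, $|\bar A(0,\ell)-A_0|\le C\gamma_k$, so we may replace $A_0$ by $\bar A(0,\ell)$. Then apply Lemma~\ref{lemT}, taking for $\psi$ the entries of $Dw$.
\end{proof}

\subsection{Comparison of the semigroups}
For an operator $T$, we write $T=O(\eta)$ if
\[
\norm T_{H_a\to H_{a-s}}\le Ce^{Ca^2}\eta\qquad\forall a\in\bR,
\]
where $s\ge0$ depends only on $n$. We write $T=O_2(\eta)$ if this holds in the Hilbert--Schmidt norm. Since $H_{-a}$ is dual to $H_a$, these relations are preserved by transposition. Under composition the bounds multiply, and one factor of type $O_2$ makes the product of type $O_2$.

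\begin{lemma}\label{lemHS}
Both $S_{1/2}$ and $S^0_{1/2}$ are $O_2(1)$. This does not require \eqref{normal}.
\end{lemma}

\begin{proof}
The embedding $\iota$ of $W^{1,2}$ into $L^2$ on a unit cube has singular values $(1+\pi^2|k|^2)^{-1/2}$, $k\in\mathbb N_0^n$. So it lies in the Schatten class of order $2n$. Decompose $\bR^n$ into the unit cubes indexed by $k\in\mathbb Z^n$. By \eqref{davies}, the map $S_{1/2n}:H_a\to H_{a-1}$ factors through $\bigoplus_ke^{-|k|}\iota$, and the other factors have norm at most $Ce^{Ca^2}$. Hence it lies in the same Schatten class. A product of $n$ such maps is Hilbert--Schmidt. The same proof applies to $S^0_{1/2}$.
\end{proof}

\begin{lemma}\label{lemS}
We have $S_1-S_1^0=O_2(\gamma)$.
\end{lemma}

\begin{proof}
Put $m=n+6$, $\tau=1/(2m)$ and $X=S_\tau-S_\tau^0$.

\emph{Step 1: smooth test functions.} Let $f\in L^2$ have compact support, and let $h$ be a Schwartz function with $|D^jh|\le e^{(a-1)|x|}$ for $j\le5$. We show that
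\begin{equation}\label{weak}
|\ip{Xf,h}|\le Ce^{Ca^2}\gamma\norm f_{(a)}.
\end{equation}
For $0\le t\le\tau$ let
\[
U(t)=\int_0^tS_sf\,ds,\qquad w(t)=\tp S^0_{\tau-t}h.
\]
Then $LU=U'-1_\Omega f$ and $w'=-\tp L_0w$. Therefore
\[
\cE(U,\tp L_0w)=\frac d{dt}\big(\ip{U,\tp L_0w}+\ip{1_\Omega f,w}\big).
\]
Integrating in $t$, we obtain
\begin{equation}\label{duhamel}
\ip{Xf,h}=\cE(U(\tau),h)+\int_0^\tau\cE(U,\tp L_0w)\,dt-\ip{1_{\bR^n\setminus\Omega}f,w(0)}.
\end{equation}
By \eqref{davies} and \eqref{gauss},
\begin{gather*}
\norm U_{(a)}+\norm{DU}_{(a)}+\norm{LU}_{(a)}\le Ce^{Ca^2}\norm f_{(a)},\\
|D^jw|\le Ce^{Ca^2}e^{(a-1)|x|}\qquad(j\le5).
\end{gather*}
Split the second argument of $\cE$ by the $\zeta_k$, and apply Lemma~\ref{lemE} with $b=0$. The first two terms of \eqref{duhamel} are then bounded by
\[
Ce^{Ca^2}\norm f_{(a)}\sum_{k\ge0}\gamma_k\,2^{k(1+n/2)}\exp(-2^{k-2}).
\]
The sum is at most $C\gamma$ by \eqref{gsum}. The last term of \eqref{duhamel} has the required bound because $\norm{e^{-|x|}}_{L^2(\bR^n\setminus B_d)}\le Cd^{-1/2}$. This proves \eqref{weak}.

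\emph{Step 2: a crude bound.} Let $J$ be convolution with a smooth kernel $\rho$. The Cauchy--Schwarz inequality gives
\[
|D^j(\tp Jh)(x)|\le e^{(a-1)|x|}\,\norm{D^j\rho}_{(|a-1|)}\norm h_{(1-a)}.
\]
For $J=S_\tau^0$, we conclude from \eqref{weak} that $S^0_\tau X=O(\gamma)$. The same holds for $\tp L$, which has the same $\gamma$ and the effective tensor $\tp A_0$. Transposing, we arrive at
\begin{equation}\label{pairs}
S_\tau^0X=O(\gamma),\qquad XS_\tau^0=O(\gamma).
\end{equation}
If $J$ is a standard mollifier of radius $\eta\le1$, we get $JX=O(\gamma\eta^{-5-n/2})$. Also $(1-J)X=O(\eta)$, because $DX=O(1)$ by \eqref{davies}. Choosing $\eta=\min(1,\gamma^{1/m})$, or letting $\eta\to0$ if $\gamma=0$, we find
\begin{equation}\label{crude}
X=O(\gamma^{1/m}).
\end{equation}

\emph{Step 3: recovery of the exponent.} Expand
\[
S_{1/2}-S_{1/2}^0=(S_\tau^0+X)^m-(S_\tau^0)^m
\]
into words in $S_\tau^0$ and $X$. The word $X^m$ is $O(\gamma)$ by \eqref{crude}. Every other word contains both letters, hence one of the pairs in \eqref{pairs}, and its remaining letters are $O(1)$. Thus $S_{1/2}-S_{1/2}^0=O(\gamma)$. Finally,
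\[
S_1-S_1^0=S_{1/2}(S_{1/2}-S_{1/2}^0)+(S_{1/2}-S_{1/2}^0)S_{1/2}^0,
\]
and Lemma~\ref{lemHS} completes the proof.
\end{proof}

\subsection{Proof of the estimate \eqref{carlK}}
Lemma~\ref{lemS} implies that for $a=0,1,2,\dots$,
\[
\int_{B_{1/4}}\int_{\bR^n}e^{2a|x|}|K(1,x,y)-K_{A_0}(1,x-y)|^2\,dx\,dy
\le Ce^{C_1a^2}\gamma^2.
\]
Multiply by $e^{-(C_1+1)a^2}$ and sum. The term $a=\lfloor|x|/(C_1+1)\rfloor$ shows that the resulting weight is at least $ce^{\kappa|x-y|^2}$ for some $\kappa>0$. We take $\kappa$ smaller than the constant $c$ in \eqref{gauss}. By \eqref{gauss} and \eqref{center}, we can then replace $A_0$ by $\bar A(y,1)$. Undoing the normalization, we get
\begin{equation}\label{locK}
\int_{B_{r/4}(z)}\big(\eps_K(y,r)-C\beta(y,r)\big)_+^2\,dy\le Cr^n\gamma(z,r)^2
\qquad\text{if } d_z>3r/4.
\end{equation}

For $r<R$ let
\[
\Omega_r=\{y\in B\cap\Omega:d_y>r\},\qquad
\Omega_r'=\{z\in2B\cap\Omega:d_z>3r/4\}.
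\]
Theorem~\ref{thmK} follows from \eqref{locK}, Theorem~\ref{thmB} and the next lemma.

\begin{lemma}\label{lemAv}
Suppose that $\int_{B_{r/4}(z)\cap\Omega_r}h(y,r)^2\,dy\le Cr^n\gamma(z,r)^2$ for all $r<R$ and $z\in\Omega_r'$. Then
\[
\int_0^R\int_{\Omega_r}h(y,r)^2\,dy\,\frac{dr}r\le C|B|.
\]
\end{lemma}

\begin{proof}
If $y\in\Omega_r$, then $B_{r/4}(y)\subset\Omega_r'$. By Fubini's theorem,
\[
\int_{\Omega_r}h^2\,dy\le C\int_{\Omega_r'}\gamma(z,r)^2\,dz
\le C\int_{\Omega_r'}\Big(\frac r{d_z}+\sum_{k\ge0}2^{-k/2}\beta(z,2^kr)^2\Big)dz.
\]
Integrate against $dr/r$. The first term contributes at most $C|B|$, because $r<4d_z/3$. By Theorem~\ref{thmB} and the bound $\beta\le C$, the $k$-th term of the sum contributes at most $C2^{-k/2}(1+k)|B|$.
\end{proof}

\section{Proof of Theorem~\ref{thmG}}\label{sec5}
We keep the normalization \eqref{normal}, for a center $z\in\Omega_r'$. If $n=2$, constants may depend on $C_P$. Let $f$ be supported in $B_{1/4}$ with $\norm f_{L^2}\le1$. Put $u=\cG f$ and $u^0=\Gamma_{A_0}*f$. Let $b=0$ if $n\ge3$, and let $b$ be the mean of $u$ on $B_{1/4}$ if $n=2$.

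\subsection{Energy bounds}

\begin{lemma}\label{lemU}
We have $\norm{Du}_{L^2(B_{2^k})}\le C$ if $n\ge3$, and $\norm{Du}_{L^2(B_{2^k})}\le C(1+k)$ if $n=2$. In both cases $\norm{u-b}_{(-1)}\le C$. If $n=2$, then $|b|\le Cd^2$.
\end{lemma}

\begin{proof}
For $n\ge3$ use the energy and Sobolev inequalities. Let $n=2$. Put $\rho_j=2^{j-2}$, and let $J\ge1$ be the largest integer with $\rho_J\le d$. Let $h_j=|B_{\rho_j}|^{-1}1_{B_{\rho_j}}\int f$. Write $f=\sum_{j=0}^Jf_j$, where
\[
f_0=f-h_0,\qquad f_j=h_{j-1}-h_j\quad(0<j<J),\qquad f_J=h_{J-1}.
\]
Each $f_j$ is supported in $B_{\rho_j}\subset\Omega$ and has $L^2$ norm at most $C/\rho_j$. For $j<J$ it has mean zero. So Poincar\'e's inequality for $j<J$, and \eqref{poinc} for $j=J$, give $\norm{D\cG f_j}_{L^2}\le C$.

For $j\ge1$ we also have $|f_j|\le C\rho_j^{-2}$. Morrey's interior decay estimate in the plane \cite{Mor} then gives, with $\mu=\mu(\lambda,\Lambda)>0$,
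\[
\norm{D\cG f_j}_{L^2(B_\rho)}\le C(\rho/\rho_j)^\mu\qquad(\rho\le\rho_j).
\]
Summing over $j$ proves the first claim, and Poincar\'e's inequality gives the second. Finally, \eqref{poinc} yields $|b|\le Cd\norm{Du}_{L^2}\le Cd(J+1)\le Cd^2$.
\end{proof}

\subsection{Decomposition of the Green's matrix}
For $v\in Y_0^{1,2}(\Omega)^N$ and $h\in L^2(\Omega)^N$ with bounded support,
\begin{equation}\label{ident}
\ip{S_1v-v,h}=-\int_0^1\ip{ADv,D(\tp S_th)}\,dt.
\end{equation}
For $v\in C_c^\infty(\Omega)^N$ this is the equation for $\tp S_th$. It extends by density, in view of \eqref{davies}. With $v=u$ it gives $u=\int_0^1S_tf\,dt+S_1u$. Likewise $u^0=\int_0^1S_t^0f\,dt+S_1^0u^0$. Since $S_1^0b=b$, we obtain
\begin{equation}\label{dec}
u-u^0=\int_0^1(S_t-S_t^0)f\,dt+T_1f+T_2f+T_3f,
\end{equation}
where
\[
T_1f=(S_1-S_1^0)(u-b),\qquad T_2f=S_1b-b,\qquad T_3f=S_1^0(u-u^0).
\]
Let $T_3'=T_3$ if $n\ge3$, and $T_3'f=T_3f-(T_3f)(0)$ if $n=2$.

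\begin{lemma}\label{lemR}
As maps from $L^2(B_{1/4})$ to $L^2(B_2)$, the operators $T_1$, $T_2$, $T_3'$ have Hilbert--Schmidt norm at most $C\gamma$.
\end{lemma}

\begin{proof}
For $T_1$ this follows from Lemmas~\ref{lemS} and \ref{lemU}.

The operator $T_2$ vanishes unless $n=2$, and it has rank at most $N$. Take $\eta\in C_c^\infty(B_d)$ with $0\le\eta\le1$, $\eta=1$ on $B_{d/2}$ and $|D\eta|\le C$. Apply \eqref{ident} to $\eta b$ and \eqref{davies} to $(1-\eta)b$. This gives
\[
\norm{T_2f}_{L^2(B_2)}\le C\norm{D(\eta b)}_{(-1)}+C\norm{(1-\eta)b}_{(-1)}
\le Cd^2e^{-d/4}\le C\gamma.
\]

For $T_3'$ it suffices to prove $|T_3'f(x)|\le C\gamma$ for each $x\in B_2$. We have $S_1^0u^0=\Psi*f$, where $\Psi=\Gamma_{A_0}-\int_0^1K_{A_0}(t,\cdot)\,dt$. For a unit vector $e$, put $w_x(\xi)=\Psi(x-\xi)^Te$. Then
\[
-\tp L_0w_x=K_{A_0}(1,x-\cdot)^Te,
\quad\text{and so}\quad
e\cdot T_3f(x)=\cE(u,w_x).
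\]
Hence $e\cdot T_3'f(x)=\cE(u,w)$, where $w=w_x$ if $n\ge3$ and $w=w_x-w_0$ if $n=2$. By \eqref{gauss},
\[
|D^jw(\xi)|\le C(1+|\xi|)^{-\nu-j}\quad(j\le3),\qquad\nu=\max(n-2,1).
\]
We have $\cE(u,w)=\sum_k\cE(u,\zeta_kw)$. Indeed, a cutoff at radius $\ell$ creates terms bounded by $C\ell^{-\nu-2}\int_{B_\ell}|u|$. These tend to zero, since $u\in L^{2n/(n-2)}$ if $n\ge3$, while the means of $|u|$ grow at most logarithmically if $n=2$.

Apply Lemma~\ref{lemE} to $\zeta_kw$, taking as the constant the mean of $u$ on $B_{2^k}$. The term containing $Lu=-f$ occurs only for $k=0$. Poincar\'e's inequality and Lemma~\ref{lemU} give
\[
|\cE(u,\zeta_kw)|\le C\gamma_k2^{k(n/2-1-\nu)}\big(1+\norm{Du}_{L^2(B_{2^k})}\big)
\le C\gamma_k2^{-k/2}.
\]
The claim now follows from \eqref{gsum}.
\end{proof}

\subsection{Proof of the estimate \eqref{carlG}}
Let $H(y)=0$ if $n\ge3$. If $n=2$, let $H(y)$ be the kernel of the bounded map $f\mapsto(T_3f)(0)$. By \eqref{dec}, for almost all $y\in B_{1/4}$ and $x\in B_2$ with $|x-y|>1/4$,
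\begin{equation}\label{kerdec}
G(x,y)-\Gamma_{A_0}(x-y)-H(y)
=T(x,y)+\int_0^1\big(K(t,x,y)-K_{A_0}(t,x-y)\big)\,dt.
\end{equation}
Here $\norm T_{L^2(B_2\times B_{1/4})}\le C\gamma$ by Lemma~\ref{lemR}. The integral converges in $L^2$ of this region. Indeed, Lemma~\ref{lemHS} and the summation over $a$ used for \eqref{locK} show that $\eps_K(\cdot,s)^2$ has mean at most $C$ on every ball of radius $s/4$.

Put $t=s^2$. By the definition of $\eps_K$ and \eqref{gauss}, the $L^2$ norm of the integrand over $|x-y|>1/4$ is at most
\[
Cs^{-n/2}e^{-c/s^2}\big(\eps_K(y,s)+|\bar A(y,s)-A_0|\big).
\]
The factor in front is bounded. Lemma~\ref{lemC} and \eqref{center} give
\[
|\bar A(y,s)-A_0|\le C\Big(\gamma+\beta(y,s)+\sum_{s\le2^{-j}\le1}\beta(y,2^{-j})\Big).
\]
So the last term of \eqref{kerdec} has $L^2$ norm at most $C(\gamma+\sigma(y,1))$ in $x$, where
\[
\sigma(y,r)=\int_0^1\big(\eps_K(y,sr)+\beta(y,sr)\big)\,s\,ds
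+\sum_{j\ge0}4^{-j}\beta(y,2^{-j}r).
\]
By \eqref{gauss} and \eqref{center}, replacing $\Gamma_{A_0}$ by $\Gamma_{y,1}$ causes an error of the same size. Thus, with $U=\{1/4<|x-y|<1\}$,
\begin{equation}\label{zero}
\norm{G(\cdot,y)-\Gamma_{y,1}(\cdot-y)-H(y)}_{L^2(U)}
\le\norm{T(\cdot,y)}_{L^2(B_2)}+C(\gamma+\sigma(y,1)).
\end{equation}

We turn to the gradient, and assume $d_y>1$. For almost every $y$, the columns of $G(\cdot,y)$ are weak solutions in $U$. To see this, regard $\cG$ as a Hilbert--Schmidt map between the $L^2$ spaces of two small disjoint balls. Its range lies in the space of weak solutions, which is closed by Caccioppoli's inequality. Expansion in an orthonormal basis shows that almost every section of the kernel lies there too.

Let $v$ be a column of $G(\cdot,y)$, and let $\bar v$ be the same column of $\Gamma_{y,1}(\cdot-y)+H(y)$. With $Q=Q_1(y)$, put $w=v-\bar v-\phi_QD\bar v$. Then
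\[
Dw=Dv-g_QD\bar v-\phi_QD^2\bar v.
\]
For $\psi\in W_0^{1,2}(U)^N$, the equations for $v$ and $\bar v$ give
\[
\int ADw\cdot D\psi=-\int F_QD\bar v\cdot D\psi-\int A(\phi_QD^2\bar v)\cdot D\psi.
\]
Since each $F_Qp$ is divergence free, the derivative on $\psi$ in the first integral on the right can be moved onto $D\bar v$. The derivatives of $\bar v$ are bounded on $U$. So both terms are at most $C\beta(y,1)\norm{D\psi}_{L^2}$. Caccioppoli's inequality now yields
\[
\norm{Dv-g_QD\bar v}_{L^2(1/2<|x-y|<3/4)}\le C\norm{v-\bar v}_{L^2(U)}+C\beta(y,1).
\]

Combining this with \eqref{zero} and undoing the normalization, we obtain
\[
\int_{B_{r/4}(z)\cap\Omega_r}\big(\eps_G(y,r)-C\sigma(y,r)\big)_+^2\,dy
\le Cr^n\gamma(z,r)^2.
\]
By Minkowski's inequality and Theorems~\ref{thmB} and \ref{thmK}, the function $\sigma$ satisfies the bound \eqref{carlG}. Lemma~\ref{lemAv} completes the proof of Theorem~\ref{thmG}.\qed

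\subsection{Proof of Corollary~\ref{cor}}
Take $r=1$. A function with bounded $C^\mu$ norm and with $L^2$ norm $\eps$ is at most $C\eps^{2\mu/(n+2\mu)}$ in the interior. If $\eps_G(y,1)\le1$, then $G(\cdot,y)-H$ is a solution with bounded $L^2(U)$ norm. By the theorems of Morrey and of De Giorgi and Nash, it has bounded H\"older norm on smaller annuli. This gives the first assertion.

For $\Omega=\bR^n$, the kernel $K(1,\cdot,y)$ has bounded H\"older norm and a Gaussian upper bound \cite{Nash,Aro,AMcT,Kim}. The same interpolation bounds the error by a power of $\eps_K(y,1)$. We then take the geometric mean with the Gaussian bound.\qed

\section{Remarks on spectral gaps and on optimality}\label{sec6}
Periodic media of high contrast can have many gaps in their spectrum; see the survey \cite{HP}. The next result limits the number of wide gaps that any geometry can produce at a given contrast. We do not claim that its exponents are optimal.

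\begin{theorem}
Let $A=\tp A$, and let $\Sigma$ be the spectrum of $-L$ in $L^2(\bR^n)^N$. For $0<\delta\le1$,
\[
\int_{\{\mu>0:\ \dist(\mu,\Sigma)\ge\delta\mu\}}\frac{d\mu}\mu\le C\delta^{-4}.
\]
In particular, $\Sigma$ has at most $C\delta^{-5}$ gaps $(a,b)\subset(0,\infty)$ with $b\ge(1+\delta)a$.
\end{theorem}

\begin{proof}
Suppose first that $\dist(1,\Sigma)\ge\delta$. Let $y\in\bR^n$ and $\ell\ge1$, and let $L_0$ be the operator of the symmetric tensor $A_0=\bar A(y,\ell)$. There are a unit vector $e$ and a number $k\in[c,C]$ such that $L_0+1$ annihilates $e\cos k(x_1-y_1)$. Multiply this function by a standard cutoff for $B_\ell(y)$, and call the product $w$. Then
\[
\norm w_{L^2}\ge c\ell^{n/2},\qquad
\norm{(L_0+1)w}_{L^2}\le C\ell^{n/2-1},\qquad
\norm w_{C^3}\le C.
\]
Let $u=(L+1)^{-1}w$. The $L^2$ norms of $u$, $Du$ and $Lu$ are at most $C\delta^{-1}\norm w_{L^2}$. We have
\[
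\norm w_{L^2}^2=\ip{u,(L_0+1)w}-\ip{(A-A_0)Du,Dw}.
\]
Lemma~\ref{lemT} therefore gives $\delta\le C_0(\ell^{-1}+\ell\beta(y,\ell))$ with $C_0\ge1$. For $\ell=2C_0/\delta$ this means $\beta(y,\ell)\ge c\delta^2$.

By scaling, $\dist(\mu,\Sigma)\ge\delta\mu$ implies $\beta(y,\ell\mu^{-1/2})\ge c\delta^2$ for every $y$. The first claim follows from Theorem~\ref{thmB} as $R\to\infty$. Each gap with $b\ge(1+\delta)a$ contains an interval of logarithmic length $c\delta$ on which $\dist(\mu,\Sigma)\ge\delta\mu/5$. This gives the second claim.
\end{proof}

Finally, no other choice of tensors in $\cA$ improves the exponent in Theorem~\ref{thmK}. Let $\eps_*(y,r)$ be the infimum over $A_0\in\cA$ of the quantity $\eps_K(y,r)$ formed with $K_{A_0}$ in place of $K_{y,r}$.

\begin{proposition}
Let $0<p<2$, $N=1$, $\lambda=1/3$, $\Lambda=1$ and $\Omega=\bR^n$. Then
\[
\sup_A\int_{(0,1)^n}\int_0^1\eps_*(y,r)^p\,\frac{dr}r\,dy=\infty,
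\]
even over isotropic coefficients depending on one variable.
\end{proposition}

\begin{proof}
Let $J$ be a large even integer, $m=J^2/2$ and $q=2\lceil(\ln J)^2\rceil$. Let $\rho$ be the $1$-periodic function equal to $-1$ on $(0,\frac12)$ and to $1$ on $(\frac12,1)$. Since $q$ is even,
\[
W_k(s)=J^{-1}\sum_{0\le j<k}\rho(q^js)
\]
is a simple random walk with step $1/J$ under Lebesgue measure on $(0,1)$. Let $\tau$ be the first $k$ with $|W_k|=1$. By Kolmogorov's inequality, $\tau>m$ on a set of measure at least $1/2$. Put
\[
b=2+W_{\min(\tau,m)},\qquad A(x)=b(x_1)^{-1}I,\qquad h(x)=\int_0^{x_1}b.
\]
Then $h$ is Lipschitz and $Lh=0$. Applying \eqref{ident} to cutoffs of $1$ and $h$, and rescaling, we see that the semigroup preserves both functions. Integrate the difference of the two kernels against $h(x)-h(y)$. This gives
\begin{equation}\label{low}
\inf_{A_0\in\cA}\big|\big(K_{A_0}(r^2,\cdot)*h\big)(y)-h(y)\big|\le Cr\,\eps_*(y,r).
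\end{equation}

Let $k<m$, and let $I$ be a $q$-adic interval of length $q^{-k}$ on which $\tau>k$. Denote its midpoint by $s_I$. The $j$-th increment of the stopped walk has a primitive bounded by $J^{-1}q^{-j}/2$. So for $x_1\in I$, the function $h$ differs from an affine function plus $J^{-1}|x_1-s_I|$ by at most $J^{-1}q^{-k-1}$.

Suppose that $|y_1-s_I|<q^{-k-1/2}<r<2q^{-k-1/2}$. The first marginal of $K_{A_0}(r^2,\cdot)$ is a centered Gaussian with variance comparable to $r^2$. The corner contributes at least $cr/J$ to the difference in \eqref{low}. The finer increments contribute at most $2rq^{-1/2}/J$, and the region $x_1\notin I$ causes a further error of at most $Cre^{-cq}$. Hence $\eps_*(y,r)\ge c/J$ for large $J$.

For each $k<m$, these pairs $(y,r)$ have measure at least $cq^{-1/2}$ with respect to $dy\,dr/r$. The ranges of $r$ for different $k$ are disjoint. So the integral is at least $cJ^{2-p}/\ln J$, which tends to infinity.
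\end{proof}

\end{document}
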